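\documentclass{amsart}

\usepackage{amssymb, amsmath, amsthm, enumerate, mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage[parfill]{parskip}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Hg}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
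\newcommand{\OO}{\mathcal{O}}
\newcommand{\ku}{\mathrm{ku}}
\newcommand{\Hb}{\overline{\mathrm{H}}}

\title{On separable deformations of blocks with abelian defect groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a finite group $G$ and an algebraically closed field $k$ of characteristic $p$. Donald and Flanigan conjectured that $kG$ deforms to a separable algebra, and the non-vanishing problem for the first Hochschild cohomology of blocks grew out of this. We prove their conjecture for every block with abelian defect groups, at every prime. The separable algebra we obtain has the same matrix sizes and decomposition numbers as the block in characteristic zero. The main step, valid for all finite groups, uses connective $K$-theory to show that every class in $\HH^2(\Z G)$ comes from a formal deformation of $\Z G$. The proofs of these results do not use the classification of finite simple groups.
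\end{abstract}

\maketitle

\section{Introduction}

Fix a finite group $G$ and a field $k$ of characteristic $p>0$. Maschke's theorem fails for $kG$ when $p$ divides $|G|$, and in 1974 Donald and Flanigan proposed that it is restored by deforming the multiplication. Their conjecture is usually stated as follows.

\begin{conjecture}[\cite{DF}]\label{conj:DF}
There is a $k[[t]]$-algebra $\Lambda$, free of finite rank, such that $\Lambda/t\Lambda\cong kG$ and $\Lambda[t^{-1}]$ is a separable $k((t))$-algebra.
\end{conjecture}

Such a $\Lambda$ is called a \emph{separable deformation}. Central idempotents lift to deformations, so the problem can be posed one block at a time. Gerstenhaber and Green \cite{GGr} observed that Conjecture \ref{conj:DF} would force $\HH^1(kG)\neq0$ when $p$ divides $|G|$, and this consequence was proved in \cite{FJL}. Its blockwise form, conjectured by Linckelmann, was recently established by Antrobus \cite{Ant} for blocks with abelian defect groups and for all blocks when $p>5$, building on \cite{ABR}.

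For abelian defect groups we prove Conjecture \ref{conj:DF} itself. Write $\Omega$ for an algebraic closure of $k((t))$. When $k$ is algebraically closed, let $\OO$ be a complete discrete valuation ring of characteristic zero with residue field $k$.

\begin{theorem}\label{thm:main}
Let $k$ be algebraically closed, and let $B$ be a block of $kG$ with abelian defect groups. Then $B$ has a separable deformation $\Lambda$, with
\[
\Omega\otimes_{k[[t]]}\Lambda\;\cong\prod_{\chi\in\Irr(B)}\mathrm{M}_{\chi(1)}(\Omega).
\]
The simple module labelled by $\chi$ has the same decomposition numbers as $\chi$, and $\Lambda$ is the reduction of a deformation over $\OO[[t]]$ of the corresponding block of $\OO G$.
\end{theorem}

In the terminology of \cite{BG}, this is a \emph{strong} solution of the Donald--Flanigan problem. For abelian Sylow subgroups we can work over any field, and with all the relevant primes at once.

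\begin{theorem}\label{thm:global}
Every finite group $G$ admits a deformation $\mathbf{A}$ of $\Z G$ over $\Z[[t]]$ with the following property. If $G$ has abelian Sylow $p$-subgroups and $k$ is any field of characteristic $p$, then $k[[t]]\otimes_{\Z[[t]]}\mathbf{A}$ is a separable deformation of $kG$, whose matrix sizes over $\Omega$ are those of $\mathbb{C}G$.
\end{theorem}

Donald and Flanigan \cite{DF} settled the case of abelian groups. Schaps \cite{Sch} dealt with cyclic Sylow subgroups, and Gerstenhaber and Schaps \cite{GS96} with normal abelian Sylow subgroups. Separable deformations can be carried along derived equivalences (see \cite{MS}), so their existence for all blocks of abelian defect is predicted by Brou\'e's abelian defect group conjecture \cite{Broue}. To our knowledge no unconditional proof was available, even for principal blocks.

Outside the abelian case there are constructions for particular families. These include blocks with dihedral defect groups \cite{ES}, symmetric groups and most other finite reflection groups \cite{GS97,GGS}, generalized quaternion groups \cite{BG,Gin}, and certain metacyclic groups \cite{GA}. For symmetric groups the Iwahori--Hecke algebra gives one integral deformation which works at every prime. Theorem \ref{thm:global} supplies a formal analogue for each group whose Sylow subgroups are all abelian.

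We do not write down the deformed multiplication. A deformation has a first-order class in $\HH^2$, and a given class meets an infinite sequence of obstructions in $\HH^3$ \cite{Ger}. The group $\HH^3(\Z G)$ is the sum of the Schur multipliers of the centralizers of class representatives, so it is often non-zero. Nevertheless, the obstructions can always be overcome.

\begin{theorem}\label{thm:unobstructed}
Let $G$ be any finite group, and let $R$ be a commutative ring which is torsion-free as an abelian group. Any classes $\kappa_1,\dots,\kappa_h\in\HH^2(RG)$ are the first-order classes of a deformation of $RG$ over $R[[t_1,\dots,t_h]]$.
\end{theorem}

To prove this we deform the group algebra of $G$ over the connective $K$-theory spectrum. There the obstruction group itself vanishes, by a theorem of Atiyah.

It remains to choose a first-order class which forces separability, whatever the higher terms may be. We use the Gerstenhaber bracket to single out such classes.

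\begin{definition}\label{def:main}
A class $\kappa\in\HH^2(kG)$ is \emph{integral} if it lies in the $k$-span of the image of $\HH^2(\Z G)$. A class $\kappa\in\HH^2(B)$ is \emph{non-degenerate} if there are classes $a_1,\dots,a_m\in \HH^*(B)$ of odd degree such that $\HH^*(B)$ is a finitely generated module over the subalgebra generated by $[\kappa,a_1],\dots,[\kappa,a_m]$.
\end{definition}

The basic example of a non-degenerate class is the first-order class of $k[[t]][x]/(x^p-tx)$, a deformation of $kC_p$. In the remaining statements $k$ is algebraically closed and $B$ is a block of $kG$.

\begin{theorem}\label{thm:criterion}
A deformation of $B$ over $k[[t]]$ with non-degenerate first-order class is separable.
\end{theorem}

\begin{theorem}\label{thm:existence}
If $B$ has abelian defect groups, then $\HH^2(B)$ contains a class which is both integral and non-degenerate.
\end{theorem}

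As in \cite{ABR,Ant}, the proof of Theorem \ref{thm:existence} combines the Batalin--Vilkovisky operator with the Brauer map, here in all cohomological degrees. Theorems \ref{thm:unobstructed}, \ref{thm:criterion} and \ref{thm:existence} together yield Theorem \ref{thm:main}.

We record two consequences. The first strengthens the non-vanishing of $\HH^1(B)$ in abelian defect \cite[Theorem 1.3]{Ant}, by replacing derivations with automorphisms.

\begin{corollary}\label{cor:out}
If $B$ has non-trivial abelian defect groups, then the algebraic group $\Out(B)$ has positive dimension.
\end{corollary}

The second holds for arbitrary defect groups. It passes from outer derivations back to deformations, though it makes no assertion about separability.

\begin{corollary}\label{cor:nonrigid}
Put $h=\dim_k\HH^1(B)$. Then $B$ has a deformation over $k[[t_1,\dots,t_h]]$ whose first-order classes are linearly independent.
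\end{corollary}

By \cite[Theorem 1.2]{Ant}, it follows that for $p>5$ every block with non-trivial defect groups has a non-trivial formal deformation.

\section{Preliminaries}

From now on $k$ is algebraically closed unless we say otherwise, $\varpi$ is a uniformizer of $\OO$, and $B=kGb$ is a block. The lift of $b$ to $\OO G$ is also written $b$. We put ${}^gx=gxg^{-1}$ and $x^g=g^{-1}xg$, and $G$ acts on $kG$ by conjugation.

\subsection{Deformations}

Let $A$ be an algebra, free of finite rank over a commutative ring $R$. A \emph{deformation} of $A$ over $S=R[[t_1,\dots,t_h]]$ is a unital $S$-algebra $\Lambda$, free of finite rank, with an isomorphism $\Lambda/(t_1,\dots,t_h)\Lambda\cong A$. After lifting a basis of $A$, the multiplication of $\Lambda$ takes the form $\mu_0+\sum_jt_j\mu_j+\cdots$, where $\mu_0$ is that of $A$. The $\mu_j$ are Hochschild $2$-cocycles, and their classes in $\HH^2(A)$ are the \emph{first-order classes} of $\Lambda$.

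A central idempotent $f$ of $A$ lifts to an idempotent $\hat f$ of $\Lambda$. By Nakayama's lemma $\hat f\Lambda(1-\hat f)$ and $(1-\hat f)\Lambda\hat f$ vanish, so $\hat f$ is central. Thus $\Lambda\hat f$ is a deformation of $Af$, and its first-order classes are those of $\Lambda$ multiplied by $f$.

Let $\Lambda$ be a deformation of $B$ over $k[[t]]$, and let $V$ be a simple $\Omega\otimes\Lambda$-module. The \emph{decomposition numbers} of $V$ are the integers $\dim_\Omega\hat fV$, where $\hat f\in\Lambda$ lifts a primitive idempotent $f$ of $B$. The same recipe applied to $\OO Gb$ gives the usual decomposition numbers. The following is a form of the well-known rigidity of separable algebras.

\begin{proposition}\label{prop:compare}
Let $\mathbf{B}$ be a deformation of $\OO Gb$ over $\OO[[t]]$, and suppose that $\Lambda=\mathbf{B}/\varpi\mathbf{B}$ is a separable deformation of $B$. Then there is a bijection between $\Irr(B)$ and the isomorphism classes of simple $\Omega\otimes\Lambda$-modules which preserves dimensions and decomposition numbers.
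\end{proposition}

\begin{proof}
The ring $S=\OO[[t]]$ is complete and local, so we may lift a decomposition of $1\in B$ into primitive idempotents to $\mathbf{B}$. To a prime $\mathfrak{p}$ of $S$ attach the list of simple modules of the geometric fibre of $\mathbf{B}$ at $\mathfrak{p}$, recording for each its dimension and the ranks of the lifted idempotents.

Let $\mathfrak{p}$ be $(t)$ or $(\varpi)$. Choose a complete discrete valuation ring $W$ dominating $S_\mathfrak{p}$, with algebraically closed residue field. In both cases the fibre at $\mathfrak{p}$ is separable, so the reduction of $W\otimes_S\mathbf{B}$ is a product of matrix algebras. Matrix units lift, and hence $W\otimes_S\mathbf{B}$ is a product of matrix algebras over $W$. An idempotent matrix over $W$ has the same rank over the residue field as over the field of fractions. So the lists attached to $(t)$ and to $(\varpi)$ both agree with the list attached to $(0)$.
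\end{proof}

\subsection{Hochschild cohomology}

We identify the graded-commutative ring $\HH^*(kG)$ with $\Hg^*(G,kG)$, as in \cite{SW}. It has $\HH^*(B)=\Hg^*(G,B)$ as a direct factor, compatibly with the bracket. By Evens' theorem \cite{Evens}, $\HH^*(B)$ is a finitely generated algebra, and $\HH^*(B,N)$ is a finitely generated module over it for each finite-dimensional $B$-bimodule $N$.

Let $\langle x,y\rangle$ be the coefficient of $1$ in $xy$, for $x,y\in kG$. The Batalin--Vilkovisky operator $\Delta\colon\HH^n(kG)\to\HH^{n-1}(kG)$ is given on normalized cochains by
\begin{equation}\label{eq:delta}
\langle(\Delta f)(x_1,\dots,x_{n-1}),x_n\rangle=\sum_{j=1}^n(-1)^{j(n-1)}\langle f(x_j,\dots,x_n,x_1,\dots,x_{j-1}),1\rangle .
\end{equation}
Tradler \cite{Tradler} showed that it determines the bracket. For $\kappa$ of degree two and $a$ homogeneous,
\begin{equation}\label{eq:bv}
[\kappa,a]=\pm\Delta(a\kappa)\pm\Delta(a)\kappa\pm a\Delta(\kappa).
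\end{equation}
Signs which depend only on degrees will play no role. Formula \eqref{eq:delta} is defined over $\Z$, and $\HH^1(\Z G)=\bigoplus_g\Hom(C_G(g),\Z)=0$, where $g$ runs over class representatives. Hence $\Delta(\kappa)=0$ whenever $\kappa$ is integral.

Now let $D$ be an abelian $p$-group of rank $r$. Put $X=\Hg^1(D,k)=\Hom(D,k^+)$, and let $Y\subseteq\Hg^2(D,k)$ be the $k$-span of the image of $\Hg^2(D,\Z)$. Both spaces have dimension $r$, and together they generate the algebra $\Hg^*(D,k)$. This algebra is a finitely generated module over its polynomial subalgebra $k[Y]$. We have $\HH^*(kD)=\Hg^*(D,k)\otimes kD$.

\begin{proposition}[{\cite[Theorem 1.1]{BKL}}]\label{prop:bkl}
For $u\in D$ and $\zeta\in\Hg^*(D,k)$ we have $\Delta(\zeta u)=\Delta_u(\zeta)u$, where $\Delta_u$ is a graded derivation of $\Hg^*(D,k)$ of degree $-1$ satisfying $\Delta_u(\xi)=\xi(u)$ for $\xi\in X$.
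\end{proposition}

Since $\Delta$ kills integral classes, $\Delta_u(Y)=0$. Comparing values on $X$ and $Y$ then gives $\Delta_{uv}=\Delta_u+\Delta_v$.

\subsection{Blocks with abelian defect groups}\label{sec:blocks}

Suppose that $B$ has an abelian defect group $D$. Fix a maximal $B$-Brauer pair $(D,e)$, and put $C=C_G(D)$ and $E=N_G(D,e)/C$. For $Q\leq D$ let $(Q,e_Q)$ be the Brauer pair contained in $(D,e)$. We write $\Br_Q\colon(kG)^Q\to kC_G(Q)$ for the Brauer homomorphism and $\lambda_f$ for the central character of a block $f$. Fix also a \emph{source idempotent} $i$, that is, a primitive idempotent of $B^D$ with $\Br_D(i)e\neq0$. We use the following standard facts.

\begin{proposition}[\cite{AB}, {\cite[Chapters 6 and 8]{Lin}}]\label{prop:blocks}\leavevmode
\begin{enumerate}[(i)]
\item Every $B$-Brauer pair is conjugate to some $(Q,e_Q)$, and $\Br_Q(i)e_Q=\Br_Q(i)$ for all $Q\leq D$.
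\item The group $E$ has order prime to $p$. If $Q$ and ${}^gQ$ are subgroups of $D$ with ${}^g(Q,e_Q)\leq(D,e)$, then conjugation by $g$ agrees on $Q$ with the action of an element of $E$.
\item We have $Z(kCe)=kDe$, and the image of $kCe$ in $k[C/D]$ is a block which is a matrix algebra.
\item For $w\in(kG)^D$ we have $\Br_D(\Tr_D^G(w))=\sum_{g\in N_G(D)/D}{}^g\!\Br_D(w)$.
\end{enumerate}
\end{proposition}

Applying $\Br_D$ to the equality in (i) shows that $\Br_D(e_Q)e\neq0$. Therefore
\begin{equation}\label{eq:central}
\lambda_{e_Q}=\lambda_e\circ\Br_D\quad\text{on }Z(kC_G(Q)).
\end{equation}

Let $\pi\colon kG\to kD$ be the projection along $G\setminus D$, and let $\varepsilon\colon kD\to k$ be the augmentation. Define a $D$-invariant linear form on $kG$ by
\[
\tau(x)=\varepsilon(\pi(ix)),\qquad\text{and put }c=\tau(1).
\]
For $x\in(kG)^D$ we have $\pi(ix)=\pi(\Br_D(i)\Br_D(x))$, and so
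\begin{equation}\label{eq:tau}
\tau(x)=\tau(\Br_D(x))=\tau(e\Br_D(x)).
\end{equation}

\begin{lemma}\label{lem:tau}
The scalar $c$ is non-zero, and $\tau=c\lambda_e$ on $Z(kC)$. The element $z=\Tr_D^G(i)$ is a unit of $Z(B)$.
\end{lemma}

\begin{proof}
Let $\bar A$ be the matrix algebra in Proposition \ref{prop:blocks}(iii). The image of $\Br_D(i)$ in $\bar A$ is a primitive idempotent, so it has trace one. The standard symmetrizing form of $k[C/D]$ restricts to a non-zero multiple of the trace on $\bar A$, and its value on this idempotent is $c$. So that multiple is $c$, and $c\neq0$. If $x\in Z(kC)$ then $ex=ve$ for some $v\in kD$, whence $\tau(x)=c\,\varepsilon(v)=c\lambda_e(x)$.

For $m\in\bar A$, the sum $\sum_{g\in C/D}gmg^{-1}$ may be computed with any pair of dual bases for the symmetrizing form. Using matrix units, we find that it is $c^{-1}\operatorname{trace}(m)$. By Proposition \ref{prop:blocks}(iv), the image of $\Br_D(z)e$ in $\bar A$ is therefore the non-zero scalar $|E|c^{-1}$. So $z$ is not nilpotent, and $Z(B)$ is local.
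\end{proof}

\section{Integral classes are unobstructed}

In this section we prove Theorem \ref{thm:unobstructed}; only its statement is needed afterwards. Making obstructions vanish by reason of parity is a familiar device in the theory of ring spectra, see for instance \cite{Rob,Ang}. We use the language of \cite{HA}, regarding ordinary rings as discrete ring spectra, and we rely on three results from the literature.

\begin{proposition}\label{prop:inputs}\leavevmode
\begin{enumerate}[(i)]
\item \cite[Theorem 16.2.0.2]{SAG} Let $S=S'\times_US''$ be a pullback of connective $\mathbb{E}_\infty$-rings, in which both maps to $U$ are surjective on $\pi_0$. Then base change gives an equivalence of $\infty$-categories of connective modules
\[
\mathrm{Mod}^{\mathrm{cn}}_S\simeq\mathrm{Mod}^{\mathrm{cn}}_{S'}\times_{\mathrm{Mod}^{\mathrm{cn}}_U}\mathrm{Mod}^{\mathrm{cn}}_{S''}.
\]
\item \cite[\S7.3.4 and Theorem 7.3.5.1]{HA} Let $A$ be an $\mathbb{E}_1$-algebra over an $\mathbb{E}_\infty$-ring $R$, let $N$ be an $A$-bimodule, and let $L$ be the fibre of the multiplication $A\otimes_RA\to A$. The space of $R$-algebra sections of the trivial square-zero extension $A\oplus N\to A$ is naturally equivalent to the space of bimodule maps $L\to N$.
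\item \cite{Atiyah,AS} For every finite group $H$, the complex $K$-group $K^1(BH)=[BH,\mathrm{U}]$ is zero.
\end{enumerate}
\end{proposition}

\subsection{Obstruction theory}

Let $R$ be a connective $\mathbb{E}_\infty$-ring, and let $A$ be an $\mathbb{E}_1$-algebra over $R$ which is free of finite rank as a module. Write $\HH^n(A/R)=\Ext^n_{A\otimes_RA^{\mathrm{op}}}(A,A)$. For a connective augmented $\mathbb{E}_\infty$-$R$-algebra $S$, let $\Def_A(S)$ be the space of connective $\mathbb{E}_1$-$S$-algebras $A'$ equipped with an equivalence of algebras $R\otimes_SA'\simeq A$. The space $\Def_A(R)$ is contractible. The equivalence in Proposition \ref{prop:inputs}(i) is symmetric monoidal, so $\Def_A$ takes pullbacks of that kind to pullbacks of spaces.

For each $S$ used below, the kernel of $\pi_0S\to\pi_0R$ is nilpotent. Looking at the lowest non-zero homotopy group of a cofibre, we see that a map of connective $S$-modules is an equivalence if it becomes one over $R$. In particular, lifting a basis of $A$ shows that every $A'\in\Def_A(S)$ is free over $S$.

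The next two lemmas are the usual obstruction theory in this setting.

\begin{lemma}\label{lem:tangent}
For $m,h\geq0$ there is a bijection $\pi_0\Def_A(R\oplus\Sigma^mR^h)\cong\HH^{m+2}(A/R)^h$. It is compatible with base change along maps $R\to R'$ of connective $\mathbb{E}_\infty$-rings.
\end{lemma}

\begin{proof}
Put $N=\Sigma^{m+1}R^h$. Then $R\oplus\Sigma^mR^h=R\times_{R\oplus N}R$, so $\Def_A(R\oplus\Sigma^mR^h)$ is the loop space of $\Def_A(R\oplus N)$ at the trivial deformation. This is the space of automorphisms of $(R\oplus N)\otimes_RA$ lying over the identity of $A$. Any endomorphism over the identity is an automorphism. By adjunction we therefore obtain the space of $R$-algebra sections of $A\oplus(N\otimes_RA)\to A$. By Proposition \ref{prop:inputs}(ii) its set of components is $\Ext^{m+1}(L,A)^h$, with $\Ext$ taken in bimodules. The definition of $L$ gives an exact sequence
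\[
\pi_{-m-1}A\longrightarrow\Ext^{m+1}(L,A)\longrightarrow\HH^{m+2}(A/R)\longrightarrow\pi_{-m-2}A,
\]
and the outer terms vanish as $A$ is connective. Each step commutes with base change.
\end{proof}

Grade the monoid algebra $R[\mathbb{N}^h]=R[t_1,\dots,t_h]$ by giving each $t_j$ weight one. Among $\mathbb{N}$-graded $R$-modules, those concentrated in weights greater than $n$ form a tensor ideal. Discarding these weights is thus a symmetric monoidal localization. Applied to $R[\mathbb{N}^h]$, it gives a tower of augmented $\mathbb{E}_\infty$-$R$-algebras
\[
\cdots\to S_2\to S_1\to S_0=R,\qquad\pi_0S_n=(\pi_0R)[t_1,\dots,t_h]/(t_1,\dots,t_h)^{n+1}.
\]

\begin{lemma}\label{lem:lift}
We have $S_1\simeq R\oplus R^h$. If $\HH^3(A/R)=0$, then $\pi_0\Def_A(S_n)\to\pi_0\Def_A(S_{n-1})$ is surjective for all $n\geq1$.
\end{lemma}

\begin{proof}
Work in graded modules truncated above weight $n$. If a module is concentrated in weight $n$, then its second and higher tensor powers vanish, so it has a unique non-unital $\mathbb{E}_\infty$-algebra structure. Hence an algebra which is $R$ in weight zero, and is otherwise concentrated in weight $n$, is a trivial square-zero extension of $R$. For $n=1$ this is the first claim.

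Let $I$ be the weight $n$ part of $S_n$. It is a free $R$-module of finite rank, and it is the fibre of $S_n\to S_{n-1}$. Put $U=S_{n-1}\otimes_{S_n}R$, formed in the truncated category. The fibre of $R\to U$ is the truncation of $I\otimes_{S_n}R$, which is $I$. It follows that $S_n\simeq S_{n-1}\times_UR$, and that $U\simeq R\oplus\Sigma I$ by the first paragraph. Forgetting the gradings, we find that $\Def_A(S_n)$ is the homotopy fibre of
\[
\Def_A(S_{n-1})\longrightarrow\Def_A(R\oplus\Sigma I).
\]
The target is connected by Lemma \ref{lem:tangent}.
\end{proof}

\subsection{Group algebras over connective $K$-theory}

Let $\ku$ be the connective complex $K$-theory spectrum. It is an $\mathbb{E}_\infty$-ring, with an $\mathbb{E}_\infty$-map $\ku\to\pi_0\ku=\Z$.

\begin{lemma}\label{lem:ku}
We have $\HH^3(\ku[G]/\ku)=0$, and the map $\HH^2(\ku[G]/\ku)\to\HH^2(\Z G)$ is surjective.
\end{lemma}

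\begin{proof}
For any $\mathbb{E}_\infty$-ring $R$, an $R[G]$-bimodule is an $R$-module with an action of $G\times G$, and $R[G]$ is induced from the trivial module for the diagonal subgroup. So its spectrum of bimodule endomorphisms is the spectrum of homotopy fixed points $R[G]^{hG}$ for the conjugation action. Splitting $G$ into conjugacy classes gives the centralizer decomposition
\[
\HH^n(R[G]/R)\cong\bigoplus_gR^n(BC_G(g)),
\]
naturally in $R$. It therefore suffices to show, for each finite group $H$, that $\ku^3(BH)=0$ and that $\ku^2(BH)\to\Hg^2(H,\Z)$ is onto.

By Bott periodicity, $\ku^3$ is represented by the $2$-connected cover $\mathrm{SU}$ of the infinite unitary group $\mathrm{U}$. As a space, $\mathrm{SU}$ is a retract of $\mathrm{U}$. Hence $\ku^3(BH)$ injects into $K^1(BH)$, which is zero by Proposition \ref{prop:inputs}(iii). Similarly $\ku^2$ is represented by $B\mathrm{U}$, and the map to $\Hg^2(-,\Z)$ by the first Postnikov section $B\mathrm{U}\to K(\Z,2)$. This has a section, given by the inclusion of $B\mathrm{U}(1)$.
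\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unobstructed}]
Suppose first that $R=\Z$. Cocycles representing $\kappa_1,\dots,\kappa_h$ define a deformation of $\Z G$ over $\Z[t_1,\dots,t_h]/(t_1,\dots,t_h)^2$, that is, a point of $\Def_{\Z G}(\Z\oplus\Z^h)$. Form the tower $(S_n)$ over $\ku$. By Lemmas \ref{lem:tangent} and \ref{lem:ku}, our point is the base change of some $A_1\in\Def_{\ku[G]}(S_1)$. By Lemmas \ref{lem:lift} and \ref{lem:ku}, we may successively choose $A_n\in\Def_{\ku[G]}(S_n)$ with $S_{n-1}\otimes_{S_n}A_n\simeq A_{n-1}$.

Each $A_n$ is free of rank $|G|$ over $S_n$. So $\pi_0A_n$ is an ordinary associative algebra, free of rank $|G|$ over $\pi_0S_n$, and it reduces to $\pi_0A_{n-1}$. Moreover $\pi_0A_1\cong\Z\otimes_{\ku}A_1$ is the deformation we started with. The inverse limit of the $\pi_0A_n$ is the required deformation of $\Z G$.

In general $R$ is flat over $\Z$, so $\HH^2(RG)=R\otimes_\Z\HH^2(\Z G)$. Write $\kappa_j=\sum_lr_{jl}\theta_l$ with $r_{jl}\in R$ and finitely many $\theta_l\in\HH^2(\Z G)$. Take a deformation of $\Z G$ with parameters $s_l$ and first-order classes $\theta_l$, and substitute $s_l=\sum_jr_{jl}t_j$.
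\end{proof}

\section{Non-degenerate classes and separability}

The point of Definition \ref{def:main} is that a bracket with the first-order class lifts to a class of the deformation which is killed by $t$.

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Let $\Lambda$ be the deformation, with multiplication $\mu=\mu_0+t\mu_1+\cdots$ on $B[[t]]$, and let $\kappa$ be the class of $\mu_1$. Choose $a_1,\dots,a_m$ as in Definition \ref{def:main}, and put $\eta_l=[\kappa,a_l]$. Hochschild cohomology of $\Lambda$ is taken over $k[[t]]$.

Up to sign, the Hochschild differential of $\Lambda$ is $[\mu,-]$. Represent $a_l$ by a cocycle $f$ for $B$, and extend it $k[[t]]$-linearly. As $[\mu_0,f]=0$, we have $[\mu,f]=tf'$ with $f'\equiv[\mu_1,f]$ modulo $t$. The Hochschild complex has no $t$-torsion, so $f'$ is a cocycle. Its class $\tilde\eta_l\in\HH^*(\Lambda)$ reduces to $\eta_l$ and satisfies $t\tilde\eta_l=0$.

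Let $N$ be a $\Lambda$-bimodule which is free of finite rank over $k[[t]]$, and put $F^n=\HH^n(\Lambda,N)$. The long exact sequence for multiplication by $t$ embeds $F^*/tF^*$ into $\HH^*(B,N/tN)$, with $\tilde\eta_l$ acting as $\eta_l$. By Evens' theorem and non-degeneracy, $\HH^*(B,N/tN)$ is finitely generated over the commutative Noetherian ring $k[\eta_1,\dots,\eta_m]$. Hence so is $F^*/tF^*$. For all large $n$ this gives
\[
F^n=tF^n+\sum_l\tilde\eta_lF^{n-\deg\eta_l}.
\]
Each $F^n$ is finitely generated over $k[[t]]$, so Nakayama's lemma removes the term $tF^n$. Therefore $tF^n=0$ for large $n$.

Put $A=\Lambda[t^{-1}]$ and $A^e=A\otimes_{k((t))}A^{\mathrm{op}}$. Every finite-dimensional $A^e$-module has the form $N[t^{-1}]$ with $N$ as above. Inverting $t$, we conclude that
\[
\Ext^n_{A^e}(A,A^e/\operatorname{rad}A^e)=0\quad\text{for large }n.
\]
So $A$ has finite projective dimension over $A^e$. Finally, extend a symmetrizing form of $B$ to a linear map $s\colon\Lambda\to k[[t]]$. The pairing $s(\mu(x,y))$ is non-degenerate modulo $t$, so $A$ is a Frobenius algebra. Then $A^e$ is self-injective, and its modules of finite projective dimension are projective. Thus $A$ is projective over $A^e$, which means that $A$ is separable.
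\end{proof}

\section{Existence of non-degenerate classes in abelian defect}

In this section $B$ has an abelian defect group $D$, and we keep the notation of \S\ref{sec:blocks}. We first show that $\HH^*(B)$ is detected on $D$ up to nilpotent elements. We then move the computation of certain brackets from $G$ to $D$, where it can be done by hand.

\subsection{Detection on the defect group}

Let $Q$ be an abelian $p$-subgroup of $G$. Write $\mathcal{N}_Q$ for the nilradical of $\Hg^*(Q,k)$, a nilpotent ideal, and put $\Hb(Q)=\Hg^*(Q,k)/\mathcal{N}_Q$. For $S<Q$ the composite $\res_S\Tr_S^Q$ on $\Hg^*(S,k)$ is multiplication by $|Q:S|$, which is zero. By Frobenius reciprocity, transfers from $S$ have square zero, and so lie in $\mathcal{N}_Q$.

Let $\mathcal{T}_Q$ be the ideal of $\Hg^*(Q,kG)$ spanned by the transfers from proper subgroups. In the decomposition
\begin{equation}\label{eq:split}
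\Hg^*(Q,kG)=\big(\Hg^*(Q,k)\otimes kC_G(Q)\big)\oplus\Hg^*\big(Q,k[G\setminus C_G(Q)]\big),
\end{equation}
the first summand is a subalgebra, and the second lies in $\mathcal{T}_Q$ by Shapiro's lemma. Projection to the first summand commutes with transfer, so it maps $\mathcal{T}_Q$ into $\mathcal{N}_Q\otimes kC_G(Q)$. It therefore induces an algebra homomorphism
\[
\beta_Q\colon\Hg^*(Q,kG)\to\Hb(Q)\otimes kC_G(Q),\qquad\ker\beta_Q=\mathcal{T}_Q+\mathcal{N}_Q\otimes kC_G(Q).
\]
Classes restricted from $G$ are invariant under $C_G(Q)$, so their first components in \eqref{eq:split} lie in $\Hg^*(Q,k)\otimes Z(kC_G(Q))$. For each block $f$ of $kC_G(Q)$ we thus obtain an algebra homomorphism
\[
\rho_{Q,f}=(\mathrm{id}\otimes\lambda_f)\circ\beta_Q\circ\res_Q\colon\HH^*(kG)\to\Hb(Q).
\]
We abbreviate $\rho_{D,e}$ to $\rho$. The next lemma is close to Linckelmann's comparison of Hochschild and block cohomology varieties \cite{Lin10}; for abelian $D$ it has a short direct proof.

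\begin{lemma}\label{lem:nil}
The kernel of $\rho$ on $\HH^*(B)$ is a nilpotent ideal.
\end{lemma}

\begin{proof}
As $\HH^*(B)$ is Noetherian and graded-commutative, it is enough to show that a homogeneous $y\in\HH^*(B)$ with $\rho(y)=0$ is nilpotent. By \eqref{eq:central} we have $\rho_{Q,e_Q}=\res_Q\circ\rho$ for $Q\leq D$. By conjugation, $\rho_{Q,f}(y)=0$ for every $B$-Brauer pair $(Q,f)$. For all other blocks $f$ of $kC_G(Q)$ we have $\rho_{Q,f}(b)=0$, so again $\rho_{Q,f}(y)=0$. Hence $\beta_Q(\res_Qy)$ is nilpotent for every abelian $p$-subgroup $Q$ of $G$, and some power of $\res_Qy$ lies in $\mathcal{T}_Q$.

We deduce by induction on $|Q|$ that $\res_Qy$ is nilpotent. Indeed, some power of $y$ restricts to zero on all proper subgroups of $Q$, and this power annihilates $\mathcal{T}_Q$ by Frobenius reciprocity.

Left multiplication $B\to\operatorname{End}_k(B)$ is a map of $G$-algebras which splits as a map of $kG$-modules. It embeds the ring $\Hg^*(G,B)$ into $\Ext^*_{kG}(B,B)$, where $G$ acts on $B$ by conjugation. By the theorem of Quillen and Carlson \cite[\S5.2]{Benson}, a homogeneous element of the latter ring is nilpotent once its restrictions to all elementary abelian $p$-subgroups are nilpotent. So $y$ is nilpotent.
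\end{proof}

\subsection{Passing from $G$ to $D$}

The map $x\mapsto\pi(ix)$ is a homomorphism of $kD$-bimodules $kG\to kD$. Composing with restriction gives a linear map
\[
T\colon\HH^*(kG)\to\HH^*(kD),\qquad T(y)=\pi(i\cdot\res_Dy).
\]
We also write $\varepsilon$ for the map $\HH^*(kD)\to\Hg^*(D,k)$ induced by the augmentation.

\begin{lemma}\label{lem:T}
For $y\in\HH^*(kG)$, the image of $\varepsilon T(y)$ in $\Hb(D)$ is $c\rho(y)$. Moreover $T\Delta=\Delta T$.
\end{lemma}

\begin{proof}
The class $\varepsilon T(y)$ is obtained by applying $\tau$ to the coefficients of $\res_Dy$. This operation takes $\mathcal{T}_D$ into $\mathcal{N}_D$. By Lemma \ref{lem:tau}, it equals $\mathrm{id}\otimes c\lambda_e$ on $\Hg^*(D,k)\otimes Z(kC)$. The first claim now follows from \eqref{eq:split}.

The subalgebra of $kG$ spanned by $1$ and $i$ is separable, so $\HH^*(kG)$ is computed by the normalized bar complex relative to it. We may thus represent $y$ by a normalized $n$-cocycle $f$ which is balanced and bilinear over this subalgebra. Let $d_1,\dots,d_n\in D$. Since $i$ commutes with $D$, multiplying any one argument of $f(d_1,\dots,d_n)$ by $i$ gives $if(d_1,\dots,d_n)$. By \eqref{eq:delta},
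\begin{align*}
\langle(T\Delta f)(d_1,\dots,d_{n-1}),d_n\rangle
&=\langle(\Delta f)(d_1,\dots,d_{n-1}),d_ni\rangle\\
&=\sum_j(-1)^{j(n-1)}\langle f(d_j,\dots,d_ni,d_1,\dots,d_{j-1}),1\rangle\\
&=\sum_j(-1)^{j(n-1)}\langle if(d_j,\dots,d_n,d_1,\dots,d_{j-1}),1\rangle\\
&=\langle(\Delta Tf)(d_1,\dots,d_{n-1}),d_n\rangle.\qedhere
\end{align*}
\end{proof}

We do not need $T$ to be multiplicative, only linear over the block cohomology $\Hg^*(D,k)^E$. For $\zeta\in\Hg^*(D,k)^E$ put
\[
a_\zeta=z^{-1}\Tr_D^G(\zeta i)\in\HH^*(B),
\]
with $z$ as in Lemma \ref{lem:tau}. This construction, and the stability property underlying the next lemma, are due to Linckelmann \cite{Lin99}.

\begin{lemma}\label{lem:projection}
For $\zeta\in\Hg^*(D,k)^E$ and $y\in\HH^*(kG)$ we have $T(a_\zeta y)=\zeta\,T(y)$.
\end{lemma}

\begin{proof}
It suffices to show that $i\cdot\res_Da_\zeta=\zeta i$ in $\Hg^*(D,kG)$. Put $Q_g=D\cap{}^gD$. The Mackey formula gives
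\begin{equation}\label{eq:mackey}
i\cdot\res_D\Tr_D^G(\zeta i)=\sum_{g\in D\backslash G/D}\Tr_{Q_g}^D\big(\res_{Q_g}({}^g\zeta)\cdot i\,{}^gi\big).
\end{equation}
Fix $g$. The $kQ_g$-module $i\,kG\,{}^gi$ is a direct summand of $kG$, so it has a basis permuted by $Q_g$. If $S$ is the stabilizer of a basis element, then the Brauer quotient $\Br_S(i)\,kC_G(S)\Br_S({}^gi)$ is non-zero. Proposition \ref{prop:blocks}(i) forces $e_S={}^g(e_{S^g})$. By Proposition \ref{prop:blocks}(ii) and the $E$-invariance of $\zeta$, the classes ${}^g\zeta$ and $\zeta$ have the same restriction to $S$.

The fixed point $i\,{}^gi$ is a sum of relative traces from such subgroups $S$. By Frobenius reciprocity we may therefore replace ${}^g\zeta$ by $\zeta$ in \eqref{eq:mackey}. The right hand side becomes $\zeta\,i\sum_g\Tr_{Q_g}^D({}^gi)=\zeta\,iz$, as required.
\end{proof}

\subsection{Construction of the class}

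Write $D=\langle u_1\rangle\times\dots\times\langle u_r\rangle$ with each $u_j\neq1$, and let $\xi_1,\dots,\xi_r$ be the basis of $X$ dual to the $u_j$. To a linear map $M\colon X\to Y$ we attach
\[
\kappa_M=\sum_jM(\xi_j)(u_j-1)\in\HH^2(kD),\qquad\partial_M=\sum_jM(\xi_j)\Delta_{u_j}.
\]
Here $\partial_M$ is the graded derivation of $\Hg^*(D,k)$ of degree one which equals $M$ on $X$ and vanishes on $Y$. In particular it does not depend on the choice of the $u_j$. Since $\Delta_{uu_j}-\Delta_u=\Delta_{u_j}$ for all $u\in D$, Proposition \ref{prop:bkl} gives
\begin{equation}\label{eq:local}
\varepsilon\Delta(\zeta\,v\,\kappa_M)=\varepsilon(v)\,\partial_M(\zeta)\qquad\text{for }v\in kD,\ \zeta\in\Hg^*(D,k).
\end{equation}

\begin{lemma}\label{lem:M}
Let $\Gamma$ be a $p'$-group of automorphisms of $D$.
\begin{enumerate}[(i)]
\item There is a $\Gamma$-equivariant isomorphism $M\colon X\to Y$ which is defined over $\Fp$.
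\item If $M\colon X\to Y$ is a $\Gamma$-equivariant isomorphism, then each homogeneous $\varphi\in k[Y]^\Gamma$ of positive degree equals $\partial_M(\zeta)$ for some $\zeta\in\Hg^*(D,k)^\Gamma$ of odd degree.
\end{enumerate}
\end{lemma}

\begin{proof}
The spaces $X$ and $Y$ arise by extension of scalars from the kernel and the cokernel of multiplication by $p$ on the finite $\Gamma$-module $\Hg^2(D,\Z)=\Hom(D,\mathbb{Q}/\Z)$. This kernel and cokernel have the same composition factors, and $\Fp\Gamma$ is semisimple. This proves (i).

For (ii), the $M(\xi_j)$ form a basis of $Y$, so $\varphi=\sum_j\varphi_jM(\xi_j)$ for homogeneous $\varphi_j\in k[Y]$. Thus $\varphi=\partial_M(\sum_j\varphi_j\xi_j)$. As $\partial_M$ commutes with $\Gamma$, we may take $\zeta$ to be the average of $\sum_j\varphi_j\xi_j$ over $\Gamma$.
\end{proof}

\begin{proposition}\label{prop:class}
Let $w\in B^D$ satisfy $\Tr_D^G(w)=b$, and let $M\colon X\to Y$ be an $E$-equivariant isomorphism. Suppose that ${}^gM=M$ for every $g\in N_G(D)$ with $\tau({}^gw)\neq0$. Then the class
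\[
\kappa=\Tr_D^G(w\kappa_M)\in\HH^2(B)
\]
is integral and non-degenerate.
\end{proposition}

\begin{proof}
The space $(kG)^D$ is spanned by orbit sums, so $w\kappa_M$ lies in the $k$-span of the image of $\Hg^2(D,\Z G)$. Transfer commutes with change of coefficients, and hence $\kappa$ is integral.

We next compute $T(\kappa)$. With $Q_g=D\cap{}^gD$ as before, the Mackey formula gives
\[
T(\kappa)=\sum_{g\in D\backslash G/D}\sum_j\Tr_{Q_g}^D\res_{Q_g}\big({}^g(M(\xi_j))\big)\cdot\pi\big(i\,{}^gw\,({}^gu_j-1)\big),
\]
where we have used that $D$ acts trivially on $kD$. Every character of $Q_g$ extends to the abelian group $D$, so restriction $\Hg^2(D,\Z)\to\Hg^2(Q_g,\Z)$ is onto. The class being transferred is therefore a restriction from $D$, and its transfer vanishes unless $Q_g=D$. We are left with
\begin{equation}\label{eq:Tkappa}
T(\kappa)=\sum_{g\in N_G(D)/D}\pi(i\,{}^gw)\cdot{}^g\kappa_M.
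\end{equation}
In particular $\varepsilon T(\kappa)=0$, so $\rho(\kappa)=0$ by Lemma \ref{lem:T}.

Let $\zeta\in\Hg^*(D,k)^E$ be homogeneous. Lemmas \ref{lem:T} and \ref{lem:projection}, together with \eqref{eq:Tkappa} and \eqref{eq:local}, give
\[
\varepsilon T\Delta(a_\zeta\kappa)=\varepsilon\Delta\big(\zeta\,T(\kappa)\big)=\sum_{g\in N_G(D)/D}\tau({}^gw)\,\partial_{\,{}^g\!M}(\zeta).
\]
By hypothesis we may replace ${}^gM$ by $M$ in each term. By \eqref{eq:tau} and Proposition \ref{prop:blocks}(iv), the coefficients $\tau({}^gw)$ add up to $\tau(b)=c$. So $\rho(\Delta(a_\zeta\kappa))$ is the image of $\partial_M(\zeta)$ in $\Hb(D)$. Now apply the algebra homomorphism $\rho$ to \eqref{eq:bv}. Since $\rho(\kappa)=0$ and $\Delta(\kappa)=0$, we obtain
\begin{equation}\label{eq:key}
\rho([\kappa,a_\zeta])=\pm\,\partial_M(\zeta)\quad\text{in }\Hb(D).
\end{equation}

Choose homogeneous generators $\varphi_1,\dots,\varphi_m$ of positive degree for the algebra $k[Y]^E$. Then $\Hb(D)$ is a finitely generated module over $k[\varphi_1,\dots,\varphi_m]$. By Lemma \ref{lem:M}(ii) and \eqref{eq:key}, there are $a_l\in\HH^*(B)$ of odd degree such that $\rho$ maps $[\kappa,a_l]$ to the image of $\varphi_l$. Let $P$ be the subalgebra of $\HH^*(B)$ generated by these brackets, and let $J$ be the kernel of $\rho$ on $\HH^*(B)$.

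The $P$-module $\HH^*(B)/J$ embeds into $\Hb(D)$, so it is finitely generated. Each $J^n/J^{n+1}$ is finitely generated over $\HH^*(B)/J$, and $J$ is nilpotent by Lemma \ref{lem:nil}. Hence $\HH^*(B)$ is a finitely generated $P$-module.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:existence}]
Take $w=z^{-1}i$, and take $M$ from Lemma \ref{lem:M}(i) with $\Gamma=E$. Then $\Tr_D^G(w)=b$. For $g\in N_G(D)$ the element $\Br_D({}^gw)$ lies in the block ${}^ge$ of $kC$. By \eqref{eq:tau}, $\tau({}^gw)$ vanishes unless $g\in N_G(D,e)$, and in that case ${}^gM=M$. So Proposition \ref{prop:class} applies.
\end{proof}

\section{Proof of existence of separable deformations}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\kappa\in\HH^2(B)$ be given by Theorem \ref{thm:existence}. Being integral, it lifts to $\HH^2(\OO G)$. By Theorem \ref{thm:unobstructed}, the lift is the first-order class of a deformation of $\OO G$ over $\OO[[t]]$. Cutting by the lift of $b$ gives a deformation $\mathbf{B}$ of $\OO Gb$. Then $\Lambda=\mathbf{B}/\varpi\mathbf{B}$ is a deformation of $B$ with first-order class $\kappa$, and it is separable by Theorem \ref{thm:criterion}. Proposition \ref{prop:compare} identifies its matrix sizes and decomposition numbers.
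\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Let $p$ be a prime dividing $|G|$ at which $G$ has abelian Sylow subgroups, and take $k=\overline{\mathbb{F}}_p$ for the moment. Let $D$ run over representatives of the conjugacy classes of defect groups of blocks of $kG$, and let $b_D$ be the sum of the block idempotents with defect group $D$. This sum is Galois invariant, so it lies in $\Fp G$. It also lies in $\Tr_D^G((kG)^D)$. By linear algebra over $\Fp$, there is $w_D\in(\Fp Gb_D)^D$ with $\Tr_D^G(w_D)=b_D$.

The group $N_G(D)/C_G(D)$ has order prime to $p$, because $C_G(D)$ contains a Sylow $p$-subgroup of $G$. So Lemma \ref{lem:M}(i) provides an $N_G(D)$-equivariant isomorphism $M_D$ defined over $\Fp$. The class
\[
\kappa_p=\sum_D\Tr_D^G(w_D\,\kappa_{M_D})\in\HH^2(\Fp G)
\]
lies in the image of $\HH^2(\Z G)$. If $b$ is a block of $kG$ with defect group $D$, then $b\kappa_p=\Tr_D^G(bw_D\,\kappa_{M_D})$. This is non-degenerate, by Proposition \ref{prop:class} applied with $w=bw_D$.

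By the Chinese remainder theorem, some $\kappa\in\HH^2(\Z G)$ reduces to $\kappa_p$ for each of these finitely many primes. Let $\mathbf{A}$ be a deformation of $\Z G$ with first-order class $\kappa$, as in Theorem \ref{thm:unobstructed}. Theorem \ref{thm:criterion} and Proposition \ref{prop:compare}, applied to each block of $\OO[[t]]\otimes_{\Z[[t]]}\mathbf{A}$, prove the statement for $k=\overline{\mathbb{F}}_p$. They apply equally when $p$ does not divide $|G|$, since then the zero class is non-degenerate. Separability and geometric matrix sizes are unaffected by extension of the ground field. The statement therefore holds for $\Fp$, and then for every field of characteristic $p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:out}]
Put $n=\dim_kB$ and $A=\prod_{\chi\in\Irr(B)}\mathrm{M}_{\chi(1)}(k)$. The group $\mathrm{GL}_n(k)$ acts on the affine space of bilinear products on $k^n$, and the stabilizers are the automorphism groups. By Theorem \ref{thm:main}, a polynomial vanishing on the orbit of $A$ vanishes on the structure constants of $\Lambda$, and hence on those of $B$. So $B$ lies in the closure of this orbit. It does not lie in the orbit itself, as it is not semisimple. The orbit of $B$ therefore has smaller dimension, which gives
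\[
\dim\Aut(B)>\dim\Aut(A)=n-|\Irr(B)|=n-\dim_kZ(B).
\]
The right hand side is the dimension of the group $B^\times/Z(B)^\times$ of inner automorphisms.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nonrigid}]
The $\OO$-module $N=\HH^2(\OO Gb)$ has finite length, and $\HH^1(\OO Gb)=0$. The long exact sequence for multiplication by $\varpi$ identifies $\HH^1(B)$ with the kernel of $\varpi$ on $N$, and embeds $N/\varpi N$ into $\HH^2(B)$. Hence $N/\varpi N$ has dimension $h$. Apply Theorem \ref{thm:unobstructed} to elements of $N$ lifting a basis of $N/\varpi N$, cut by the lift of $b$, and reduce modulo $\varpi$.
\end{proof}

\begin{thebibliography}{GGS01}

\bibitem[AB79]{AB} J.~L. Alperin and M. Brou\'e, \emph{Local methods in block theory}, Ann. of Math. \textbf{110} (1979), 143--157.

\bibitem[Ang08]{Ang} V. Angeltveit, \emph{Topological Hochschild homology and cohomology of $A_\infty$ ring spectra}, Geom. Topol. \textbf{12} (2008), 987--1032.

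\bibitem[Ant26]{Ant} M. Antrobus, \emph{On non-vanishing of the first Hochschild cohomology of blocks}, arXiv:2611.18285.

\bibitem[ABR26]{ABR} M. Antrobus, B. Briggs and L. Rubio y Degrassi, \emph{Outer derivations on blocks of group algebras}, arXiv:2601.09602.

\bibitem[Ati61]{Atiyah} M.~F. Atiyah, \emph{Characters and cohomology of finite groups}, Publ. Math. IH\'ES \textbf{9} (1961), 23--64.

\bibitem[AS69]{AS} M.~F. Atiyah and G.~B. Segal, \emph{Equivariant $K$-theory and completion}, J. Differential Geom. \textbf{3} (1969), 1--18.

\bibitem[BG08]{BG} N. Barnea and Y. Ginosar, \emph{A separable deformation of the quaternion group algebra}, Proc. Amer. Math. Soc. \textbf{136} (2008), 2675--2681.

\bibitem[Ben91]{Benson} D.~J. Benson, \emph{Representations and cohomology II}, Cambridge University Press, 1991.

\bibitem[BKL21]{BKL} D. Benson, R. Kessar and M. Linckelmann, \emph{On the BV structure of the Hochschild cohomology of finite group algebras}, Pacific J. Math. \textbf{313} (2021), 1--44.

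\bibitem[Bro90]{Broue} M. Brou\'e, \emph{Isom\'etries parfaites, types de blocs, cat\'egories d\'eriv\'ees}, Ast\'erisque \textbf{181--182} (1990), 61--92.

\bibitem[DF74]{DF} J.~D. Donald and F.~J. Flanigan, \emph{A deformation-theoretic version of Maschke's theorem for modular group algebras: the commutative case}, J. Algebra \textbf{29} (1974), 98--102.

\bibitem[ES93]{ES} K. Erdmann and M. Schaps, \emph{Deformation of tame blocks and related algebras}, Israel Math. Conf. Proc. \textbf{7} (1993), 25--44.

\bibitem[Eve61]{Evens} L. Evens, \emph{The cohomology ring of a finite group}, Trans. Amer. Math. Soc. \textbf{101} (1961), 224--239.

\bibitem[FJL93]{FJL} P. Fleischmann, I. Janiszczak and W. Lempken, \emph{Finite groups have local non-Schur centralizers}, Manuscripta Math. \textbf{80} (1993), 213--224.

\bibitem[Ger64]{Ger} M. Gerstenhaber, \emph{On the deformation of rings and algebras}, Ann. of Math. \textbf{79} (1964), 59--103.

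\bibitem[GGS01]{GGS} M. Gerstenhaber, A. Giaquinto and M.~E. Schaps, \emph{The Donald--Flanigan problem for finite reflection groups}, Lett. Math. Phys. \textbf{56} (2001), 41--72.

\bibitem[GG94]{GGr} M. Gerstenhaber and D.~J. Green, \emph{A group-theoretic consequence of the Donald--Flanigan conjecture}, J. Algebra \textbf{166} (1994), 356--363.

\bibitem[GS96]{GS96} M. Gerstenhaber and M.~E. Schaps, \emph{The modular version of Maschke's theorem for normal abelian $p$-Sylows}, J. Pure Appl. Algebra \textbf{108} (1996), 257--264.

\bibitem[GS97]{GS97} M. Gerstenhaber and M.~E. Schaps, \emph{Hecke algebras, $U_q\mathrm{sl}_n$, and the Donald--Flanigan conjecture for $S_n$}, Trans. Amer. Math. Soc. \textbf{349} (1997), 3353--3371.

\bibitem[Gin19]{Gin} Y. Ginosar, \emph{Separable deformations of the generalized quaternion group algebras}, arXiv:1902.04296.

\bibitem[GA23]{GA} Y. Ginosar and A. Amsalem, \emph{An inductive method for separable deformations}, arXiv:2306.16727.

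\bibitem[Lin99]{Lin99} M. Linckelmann, \emph{Transfer in Hochschild cohomology of blocks of finite groups}, Algebr. Represent. Theory \textbf{2} (1999), 107--135.

\bibitem[Lin10]{Lin10} M. Linckelmann, \emph{Hochschild and block cohomology varieties are isomorphic}, J. Lond. Math. Soc. \textbf{81} (2010), 389--411.

\bibitem[Lin18]{Lin} M. Linckelmann, \emph{The block theory of finite group algebras, Vol. II}, Cambridge University Press, 2018.

\bibitem[Lur17]{HA} J. Lurie, \emph{Higher algebra}, 2017.

\bibitem[Lur18]{SAG} J. Lurie, \emph{Spectral algebraic geometry}, 2018.

\bibitem[MS96]{MS} C. Mejer and M. Schaps, \emph{Separable deformations of blocks with abelian defect group and of derived equivalent global blocks}, Canad. Math. Soc. Conf. Proc. \textbf{18} (1996), 505--518.

\bibitem[Rob89]{Rob} A. Robinson, \emph{Obstruction theory and the strict associativity of Morava $K$-theories}, in Advances in homotopy theory, London Math. Soc. Lecture Note Ser. \textbf{139} (1989), 143--152.

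\bibitem[Sch94]{Sch} M. Schaps, \emph{A modular version of Maschke's theorem for groups with cyclic $p$-Sylow subgroups}, J. Algebra \textbf{163} (1994), 623--635.

\bibitem[SW99]{SW} S.~F. Siegel and S.~J. Witherspoon, \emph{The Hochschild cohomology ring of a group algebra}, Proc. London Math. Soc. \textbf{79} (1999), 131--157.

\bibitem[Tra08]{Tradler} T. Tradler, \emph{The Batalin--Vilkovisky algebra on Hochschild cohomology induced by infinity inner products}, Ann. Inst. Fourier \textbf{58} (2008), 2351--2379.

\end{thebibliography}

\end{document}
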